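\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=3cm]{geometry}
\setenumerate{label={\normalfont(\arabic*)}}
\newcommand{\Izh}{\dim_{\mathrm{Izh}}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tZ}{\widetilde{Z}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\rk}{rk}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
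\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Hopf--Stiefel inequality over function fields of quadrics]{The Hopf--Stiefel inequality for quadratic forms over function fields of quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ and $q$ be anisotropic quadratic forms over an arbitrary field, possibly degenerate, and suppose that $q$ has isotropy index $i\geq 1$ over the function field of $p$. We prove that $\dim q-i\geq i\circ\Izh p$, where $\circ$ is the Hopf--Stiefel function and $\Izh p$ is the Izhboldin dimension. No other relation holds between these three integers. This proves Scully's conjectural extension of Hoffmann's separation theorem in full. It also carries his extended Karpenko and Karpenko--Merkurjev theorem from quasilinear forms to all forms, apart from its refinement in the case where $\Izh p$ is a power of $2$. We prove that refinement in characteristic not $2$, with forms having binary upper motive in the role of Pfister neighbours. The main inequality comes from a count of secant lines and needs no Steenrod operations.
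\end{abstract}

\maketitle

\section{Introduction}\label{SECintro}

How large a totally isotropic subspace can an anisotropic quadratic form acquire over the function field of a quadric? Several of the central theorems on quadratic forms are partial answers to this question. In this article we give the complete answer in terms of the dimension of the form and the Izhboldin dimension of the quadric.

Let $F$ be any field, and let $p$ and $q$ be anisotropic quadratic forms of dimension $\geq2$ over $F$. In characteristic $2$ they may be degenerate. Write $F(p)$ for the function field of the projective quadric $p=0$, and $\ii_0(\phi)$ for the largest dimension of a totally isotropic subspace of a form $\phi$. Put $\ii_1(p)=\ii_0(p_{F(p)})$. Throughout, we use the notation
$$ i=\ii_0(q_{F(p)}),\qquad k=\dim q-2i,\qquad d=\Izh p=\dim p-\ii_1(p), $$
and $s$ is the integer with $2^s<\dim p\leq2^{s+1}$. The separation theorem (\cite{Hoffmann,HL}) says that $i=0$ if $\dim q\leq2^s$. Scully proposed an extension to forms $q$ of any dimension.

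\begin{conjecture}[{\cite{ScullyHyp}, \cite[Conj.~1.1]{ScullyKM}}]\label{CONJ}
If $i\geq1$, then $\dim q=a2^{s+1}+\epsilon$ for some integers $a\geq1$ and $\epsilon\in[-k,k]$.
\end{conjecture}

In characteristic not $2$, he proved this for $k<2^{s-1}$ in \cite{ScullyHyp}, and for $\dim p>2k-2^{s-1}$ in \cite{ScullySep}. The latter range includes all $k\leq 2^{s-1}+2^{s-2}$. In \cite{ScullyKM} he settled the case of quasilinear forms (diagonal forms in characteristic $2$). There he obtained a stronger statement involving $d$, namely \cite[Thm.~1.2]{ScullyKM}, and predicted that it extends to all forms. The proof rests on the additivity of quasilinear forms. To our knowledge, both the conjecture and this prediction have remained open.

For positive integers $a$ and $b$, set
$$ a\circ b=\min_{r\geq0}\;2^r\big(\lceil a/2^r\rceil+\lceil b/2^r\rceil-1\big). $$
By \cite{Plagne}, this is the Hopf--Stiefel function: the least $n$ for which $(x+y)^n$ lies in the ideal $(x^a,y^b)$ of $\mathbb{F}_2[x,y]$. Our main result is the following.

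\begin{theorem}\label{THMmain}
For arbitrary $F$, $p$ and $q$ as above with $i\geq1$, we have
$$ \dim q-i\;\geq\; i\circ\Izh p. $$
\end{theorem}

The bound is exact: over a suitable extension of any given field, every triple $(\Izh p,i,\dim q)$ that satisfies it occurs (Proposition \ref{PROPoptimal}). An equivalent statement is that $\binom{i+k}{l}$ is even for $k<l<d$. The closest earlier results of this shape are in \cite[\S4]{ScullyHyp}, where the same coefficients are shown to be even for $k<l\leq(\dim p-1)/2$ in characteristic not $2$.

We first note that the theorem contains the known bounds on $i$ in terms of $d$.

\begin{corollary}\label{CORclassical}
Let $2^u$ be the largest power of $2$ dividing $d$. Then:
\begin{enumerate}
\item $\ii_1(p)\leq2^u$, and in particular $d\geq2^s$;
\item if $i\geq1$, then $i\leq\dim q-d$ and $i\leq\max\{\dim q-d-2^u,2^u\}$.
\end{enumerate}
\begin{proof}
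(1) For $q=p$ the theorem reads $\ii_1(p)\circ d\leq d$. Hence there is an $r$ with $2^r\mid d$ and $\ii_1(p)\leq2^r$. If $d<2^s$, this gives $\dim p\leq d+2^u\leq2^s$, which is false.

(2) Every term in the minimum defining $i\circ d$ is at least $d$. If $i>2^u$, every term is at least $d+2^u$. Indeed, $2^r(\lceil i/2^r\rceil-1)\geq2^u$ when $r\leq u$, and $2^r\lceil d/2^r\rceil\geq d+2^u$ when $r>u$.
\end{proof}
\end{corollary}

Part (1) is Karpenko's theorem \cite{Karpenko03}, whose characteristic $2$ cases were established by three separate arguments in \cite{Primozic,ScullyTS,Karpenko22}. The first inequality in (2) is due to Karpenko--Merkurjev \cite{KM} and Totaro \cite{Totaro}. The second was proved in \cite{ScullyBound} in characteristic not $2$ and for quasilinear forms. None of these results is used in the proof of Theorem \ref{THMmain}. The main new consequence is the following.

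\begin{corollary}\label{CORconj}
Suppose that $i\geq1$, and put $y_r=\lceil d/2^r\rceil-1$ for $r\geq0$.
\begin{enumerate}
\item Conjecture \ref{CONJ} holds.
\item If $d>2^s$, then one of the following holds:
\begin{itemize}
\item[$\mathrm{(a)}$] $\dim q=a2^{s+2}+\epsilon$ for some integers $a\geq1$ and $\epsilon\in[-k,k]$;
\item[$\mathrm{(b)}$] there are integers $0\leq r\leq s-1$, $1\leq x<2^{s+1-r}-y_r$ and $a\geq0$ such that $k\geq y_r2^r$ and $\dim q-a2^{s+2}\in[(x+y_r)2^{r+1}-k,\;x2^{r+1}+k]$.
\end{itemize}
\end{enumerate}
\begin{proof}
Since $[\dim q-k,\dim q+k]=[2i,2(i+k)]$, assertion (1) says that $[i,i+k]$ contains a multiple of $2^s$, and (a) says that it contains a multiple of $2^{s+1}$. By the theorem there is an $r$ such that, with $n=2^r\lceil i/2^r\rceil$,
$$ [n,n+y_r2^r]\subseteq[i,i+k]. $$
If $r\geq s$, then $2^s\mid n$. If $r<s$, then $y_r2^r\geq2^s-2^r$ because $d\geq2^s$, so the smaller interval again contains a multiple of $2^s$. This proves (1).

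Suppose that $d>2^s$ and that (a) fails. Then $r\leq s$. Moreover $r\neq s$, since $y_s=1$ and one of $n$, $n+2^s$ would be divisible by $2^{s+1}$. So we can write $n=a2^{s+1}+x2^r$ with $a\geq0$, $x\geq1$ and $x+y_r<2^{s+1-r}$. The displayed inclusion now gives (b).
\end{proof}
\end{corollary}

For quasilinear forms, these are parts (1), (2)(i) and (2)(iii) of \cite[Thm.~1.2]{ScullyKM}. The remaining part (2)(ii) concerns the case $d=2^s$, and separates quasi-Pfister neighbours from other forms. To treat this case, call a form \emph{nondegenerate} if its projective quadric is smooth. Say that a nondegenerate anisotropic form is of \emph{Rost type} if the upper motive of its quadric, with $\mathbb{F}_2$-coefficients, is binary, that is, a sum of two Tate motives over an algebraic closure. Pfister neighbours are of Rost type. The converse is a conjecture of Vishik (\cite[Conj.~4.21]{VishikMot}), known for $s\leq3$ in characteristic not $2$ (\cite{Karpenko01}).

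\begin{theorem}\label{THMborder}
Suppose that $p$ and $q$ are nondegenerate, $s\geq1$, $i\geq1$ and $k<2^s$, and that $[i,i+k]$ contains an odd multiple $c$ of $2^s$. Then $d=2^s$, and the following hold.
\begin{enumerate}
\item For every field extension $L/F$, the form $p_L$ is isotropic if and only if $\ii_0(q_L)\geq i$.
\item If $\operatorname{char}F\neq2$ and $p$ is not of Rost type, then $s\geq2$ and
$$\max\{c-i,\;i+k-c\}\geq3\cdot2^{s-2}.$$
\end{enumerate}
\end{theorem}

The cases $q=p$ and $k=0$ of (2) go back to \cite{IV} and \cite{ScullyHyp}, respectively.

\begin{corollary}\label{CORborder}
Suppose that $\operatorname{char}F\neq2$, $i\geq1$, $k<d=2^s$, and $p$ is not of Rost type. Then either $\mathrm{(a)}$ of Corollary \ref{CORconj} holds, or $s\geq2$, $k\geq3\cdot2^{s-2}$ and $\dim q=a2^{s+2}\pm\epsilon$ for some integers $a\geq0$ and $\epsilon\in[2^{s+1}-k,\;2^{s-1}+k]$.
\begin{proof}
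Binary forms are of Rost type, so $s\geq1$. If (a) fails, then Corollary \ref{CORconj} (1) shows that Theorem \ref{THMborder} applies. Put $\alpha=c-i$ and $\beta=i+k-c$, so that $k=\alpha+\beta$ and $\dim q=2c+\beta-\alpha$. Since $2c\equiv2^{s+1}\pmod{2^{s+2}}$, we can take $\epsilon=2^{s+1}-|\alpha-\beta|$.
\end{proof}
\end{corollary}

The second alternative is case (2)(ii) of \cite[Thm.~1.2]{ScullyKM} with parameters $r=s-2$ and $x=1$. So that theorem holds in its entirety in characteristic not $2$, with ``of Rost type'' in place of ``a quasi-Pfister neighbour''.

Three things are not proved here. First, we cannot replace ``of Rost type'' by ``a Pfister neighbour'' when $s\geq4$. For $q=p$, this would settle the conjecture that forms with maximal splitting and dimension $>2^s+2^{s-2}$ are Pfister neighbours (see \cite{IV}). Second, we do not prove Theorem \ref{THMborder} (2) in characteristic $2$. Third, for quasilinear forms \cite[Thm.~4.1]{ScullyKM} gives further information in terms of the norm degree and an invariant $\Delta(p)$. We do not recover this, and Remark \ref{REMnormdegree} describes an obstacle to extending it.

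The proof of Theorem \ref{THMmain} is modelled on the argument of Hopf and Stiefel for nonsingular bilinear maps of real vector spaces (see \cite[Ch.~12]{Shapiro}). A general line meets the quadric $p=0$ in a point of degree $2$. The isotropic subspace of $q$ over that point descends to a $2i$-dimensional subspace over the field of definition of the line. The Chern classes of the complement vanish above degree $k$, modulo cycles of even degree. The resulting relation contains error terms, and we remove them by specializing to lines through the generic point of the quadric. The use of pairs of points follows the approach of Rost and Merkurjev to the degree formula, extended to all characteristics by Haution \cite{Haution}. Discarding cycles on anisotropic varieties is the idea behind Vishik's isotropic Chow groups \cite{VishikIso}. Lemma \ref{LEMcover} is in the spirit of the formulas of Fulton and MacPherson \cite{FM}.

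\section{Preliminaries}\label{SECprelim}

We refer to \cite{EKM} for quadratic forms and to \cite{Fulton} for intersection theory. Projective bundles parametrize lines. A closed point of an $F$-scheme is \emph{odd} if its degree over $F$ is odd.

\subsection{Quadratic Forms}
An anisotropic form stays anisotropic over purely transcendental extensions (\cite[Lem.~7.15]{EKM}) and, by Springer's theorem, over extensions of odd degree (\cite[Cor.~18.5]{EKM}). Thus a scheme that maps to an anisotropic quadric has no odd points. If $\phi$ and $\psi$ are anisotropic over $F$, then $\phi\perp z\psi$ is anisotropic over the rational function field $F(z)$, as one sees by comparing degrees in $z$. All of this holds for degenerate forms.

\begin{lemma}\label{LEManisotropic}
Any quadratic form $\phi$ has an anisotropic subspace of codimension $\ii_0(\phi)$ over some purely transcendental extension.
\begin{proof}
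Write $\phi\simeq\phi_{\mathrm{an}}\perp m\mathbb{H}\perp m'\langle0\rangle$, where $\phi_{\mathrm{an}}$ is anisotropic and $\mathbb{H}$ is the hyperbolic plane. After adjoining indeterminates $z_1,\dots,z_m$, this contains the anisotropic form $\phi_{\mathrm{an}}\perp\langle z_1,\dots,z_m\rangle$ in codimension $m+m'$. Clearly $m+m'\leq\ii_0(\phi)$. Equality holds because an anisotropic subspace meets a totally isotropic one trivially.
\end{proof}
\end{lemma}

\subsection{Chern Classes Modulo Even Degrees}
Let $Z$ be a projective $F$-scheme, possibly singular. The Chern classes of vector bundles generate a commutative graded ring of operators on $\CH(Z)$. Let $A(Z)$ be its quotient by the homogeneous ideal of those $u$ for which $\deg(u\cap\gamma)$ is even for all $\gamma\in\CH(Z)$. This is a graded $\mathbb{F}_2$-algebra. We write $u_m$ for the component of degree $m$ of an element $u$. If $Z$ is integral, we put $\int u=\deg(u\cap[Z])\bmod2$.

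\begin{lemma}\label{LEMinjective}
Let $\cE\to\cF$ be a homomorphism of vector bundles on $Z$ which is injective on the fibre at every odd point. Then $c(\cF)/c(\cE)\in A(Z)$ vanishes in degrees $>\rk\cF-\rk\cE$. In particular, $c(\cE)=c(\cF)$ in $A(Z)$ if the ranks agree.
\begin{proof}
The locus $Z'$ where injectivity fails is closed and has no odd points. Off $Z'$, the cokernel is a vector bundle of rank $\rk\cF-\rk\cE$. By the localization sequence, a component of higher degree therefore sends every class on $Z$ to the class of a cycle on $Z'$.
\end{proof}
\end{lemma}

\subsection{Double Covers}\label{SUBSECcovers}
Let $\pi\colon\tZ\to Z$ be finite and flat of degree $2$, and suppose that $\tZ$ has no odd points. The fibre over an odd point $z$ is then the spectrum of a quadratic field extension of $F(z)$. Let $\delta$ be the line bundle $\pi_*\cO/\cO$. For a line bundle $\cL$ on $\tZ$, define elements of $A(Z)$ by
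$$ t=c_1(\delta),\qquad \nu(\cL)=c_2(\pi_*\cL). $$

\begin{lemma}\label{LEMcover}
For line bundles $\cL$ and $\cL'$ on $\tZ$, the following hold in $A(Z)$:
\begin{enumerate}
\item $c(\pi_*\cL)=c(\pi_*\cL\otimes\delta^{-1})=1+t+\nu(\cL)$;
\item $\nu(\cL\otimes\cL')=\nu(\cL)+\nu(\cL')$.
\end{enumerate}
\begin{proof}
(1) Let $C\subset Z$ be an integral curve and $\widetilde C=\pi^{-1}(C)$. Riemann--Roch on $C$ and on $\widetilde C$ gives
$$ \deg\big((c_1(\pi_*\cL)-c_1(\pi_*\cO))\cap[C]\big)=\chi(\widetilde C,\cL)-\chi(\widetilde C,\cO)=\deg\big(c_1(\cL)\cap[\widetilde C]\big), $$
which is even. Hence $c_1(\pi_*\cL)=t$. Twisting by $\delta^{-1}$ changes $c_1$ by $2t=0$ and $c_2$ by $t\,c_1(\pi_*\cL)+t^2=0$.

(2) It suffices to test the identity on each integral surface in $Z$, or on a projective birational model of it. After base change to a suitable model, we may assume that there are line subbundles $\cM\subset\pi_*\cL$ and $\cM'\subset\pi_*\cL'$. The adjoint maps $\pi^*\cM\to\cL$ and $\pi^*\cM'\to\cL'$ are nonzero on each fibre of $\pi$. So they are isomorphisms over each odd point, and the same is true of their tensor product. Push the three maps forward and apply Lemma \ref{LEMinjective}. With $m=c_1(\cM)$ and $m'=c_1(\cM')$, we get
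$$ \nu(\cL)=m(m+t),\qquad\nu(\cL')=m'(m'+t),\qquad\nu(\cL\otimes\cL')=(m+m')(m+m'+t), $$
and the claim follows.
\end{proof}
\end{lemma}

\subsection{The Hopf--Stiefel Function}
Recall that $\binom{a+m}{m}$ is odd precisely when the binary expansions of $a,m\geq0$ have no digit $1$ in common. In that case we call $a$ and $m$ \emph{disjoint}.

\begin{lemma}\label{LEMdigits}
Let $i,d\geq1$ and $k$ be integers. If $\binom{-i}{m}$ is even for every $m\geq0$ with $k<m<d$, then $i\circ d\leq i+k$.
\begin{proof}
Put $a=i-1$ and $b=d-1$. Let $a_r$ and $b_r$ be the results of rounding $a$ and $b$ down to multiples of $2^r$. The $r$th term in the definition of $i\circ d$ is $a_r+b_r+2^r$. Take the least $r$ for which $a_r$ and $b_r$ are disjoint, and set $m=b_r+2^r-1-(a-a_r)$. Then $m$ and $a$ are disjoint, so $\binom{-i}{m}=\pm\binom{a+m}{m}$ is odd. If $r=0$, then $m=b$. If $r>0$, then $a$ and $b$ both contain the digit $2^{r-1}$, so $m<b_r+2^{r-1}\leq b$. In either case $m<d$, whence $m\leq k$. Thus $i+k\geq a+1+m=a_r+b_r+2^r$.
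\end{proof}
\end{lemma}

\section{Secant Lines of an Anisotropic Quadric}\label{SECsecant}

This section involves only the form $p$. Let $V$ be its underlying space, and let $X\subset\PP(V)$ be its quadric, an integral scheme of dimension $D=\dim p-2$. Let $\eta$ be the generic point of $X$. Fix an integral projective scheme $T$ and a birational morphism $f\colon T\to X$. Choose a dense open subset $X_0\subset X$ over which $f$ is an isomorphism, and view it also as an open subset of $T$.

\subsection{The Variety of Secants}\label{SUBSECconstruction}
Let $\Gamma$ be the Grassmannian of lines in $\PP(V)$. It has dimension $2D$ and carries the tautological subbundle $\cS\subset V\otimes\cO$ of rank $2$. Let $I\subset\Gamma\times X$ be the scheme of pairs consisting of a line and a point on it. It is a $\PP^D$-bundle over $X$, hence integral. The projection $I\to\Gamma$ is finite and flat of degree $2$ over the dense open set $\Gamma^\circ$ of lines not contained in $X$. Its generic fibre is the generic point of $I$, which lies over $\eta$. This fibre is therefore a subscheme of length $2$ of $T_{F(\Gamma)}$, and it defines a rational map from $\Gamma$ to the Hilbert scheme $\Hilb^2(T)$.

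Let $Z\subset\Gamma\times\Hilb^2(T)$ be the closure of the graph. It is integral, projective and birational to $\Gamma$. The universal subscheme pulls back to a closed subscheme $\tZ\subset Z\times T$, and $\pi\colon\tZ\to Z$ is finite and flat of degree $2$. Since $\tZ$ maps to $X$, we are in the situation of \S\ref{SUBSECcovers}. We omit pull-backs of bundles from the notation. In particular, $\nu(\cL)\in A(Z)$ is defined for every line bundle $\cL$ on $T$.

Put $I_Z=I\times_\Gamma Z$. Let $Z^\circ\subset Z$ and $I_Z^\circ\subset I_Z$ be the preimages of $\Gamma^\circ$. The schemes $\tZ$ and $I_Z^\circ$ are flat over $Z$ and have the same generic fibre, the spectrum of a field. So both are integral. It follows that $\tZ\to Z\times X$ factors through $I_Z$, and that
\begin{equation}\label{EQsame}
\tZ\cap(Z^\circ\times X_0)=I_Z^\circ\cap(Z^\circ\times X_0)
\end{equation}
as closed subschemes of $Z^\circ\times X_0$.

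\begin{lemma}\label{LEMtautological}
Put $x=\nu(\cO_X(1))$. Then $c(\cS^\vee)=1+t+x$ in $A(Z)$.
\begin{proof}
The morphism $\tZ\to I_Z\subset\PP(\cS)$ gives a restriction map $\cS^\vee\to\pi_*\cO_X(1)$. Let $z$ be an odd point. If a nonzero linear form on the line attached to $z$ vanished on $\pi^{-1}(z)$, then its zero would be an $F(z)$-point of $X$. There is no such point, so Lemmas \ref{LEMinjective} and \ref{LEMcover} apply.
\end{proof}
\end{lemma}

\subsection{Specialization to the Generic Point}
Let $\omega=c_D(V/\cS)$. On $\Gamma$, this is the class of the $\PP^D$ of lines through a given rational point, and $c_1(\cS^\vee)$ restricts to the hyperplane class of that $\PP^D$. Hence
\begin{equation}\label{EQone}
\int\omega\,t^D=1.
\end{equation}
The Izhboldin dimension enters through the next result.

\begin{proposition}\label{PROPspecial}
For every line bundle $\cL$ on $T$ and every $u\in A(Z)$, we have
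$$ \int\omega\,t^{\ii_1(p)-1}\,\nu(\cL)\,u=0. $$
\begin{proof}
Write $\ii_1=\ii_1(p)$. We may assume that $u$ is homogeneous of degree $D-\ii_1-1$. Represent it by an integral polynomial in Chern classes, and put
$$ b=c_1(\cS^\vee)^{\ii_1-1}\,c_2(\pi_*\cL)\,u,\qquad e=\deg(\omega\,b\cap[Z]). $$
By Lemma \ref{LEMtautological}, we have to show that $e$ is even.

Let $B=\PP(\cS)$ over $Z$, and let $\rho\colon B\to\PP(V)$ be the natural surjection. The push-forward to $Z$ of $c_1(\cO(1))^{D+1}\cap[B]$ is $\omega\cap[Z]$. Therefore $\rho_*(b\cap[B])=e[\PP(V)]$. The preimage of the Cartier divisor $X$ is the Cartier divisor $I_Z$ on $B$. Intersection with a Cartier divisor commutes with Chern classes and satisfies the projection formula, so $\rho_*(b\cap[I_Z])=e[X]$ in $\CH_D(X)$. Let $K=F(X)$, and let $B_\eta=\rho^{-1}(\eta)$, a projective $K$-scheme. Restricting to $\eta$ gives
\begin{equation}\label{EQfibre}
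e=\deg_K(b\cap[B_\eta]).
\end{equation}

Let $B_\eta^\circ=B_\eta\cap I_Z^\circ$. By \eqref{EQsame}, the map $B_\eta^\circ\to Z$ lifts to $\tZ$, and the composite $B_\eta^\circ\to\tZ\to T$ factors through the generic point of $T$. Thus $\cL$ pulls back to a trivial bundle on $B_\eta^\circ$. Pulling back the surjection $\pi^*\pi_*\cL\to\cL$, we see that the rank $2$ bundle $\pi_*\cL$ has a trivial quotient line bundle on $B_\eta^\circ$. Its second Chern class vanishes there. Consequently, $c_2(\pi_*\cL)\,u\cap[B_\eta]$ is the class of a cycle of dimension $\ii_1-1$ supported on $B_\eta\setminus B_\eta^\circ$.

Let $v\in V_K$ be an isotropic vector representing $\eta$. Each point of $B_\eta$ determines a line through $[v]$, so there is a proper morphism $B_\eta\to\PP(V_K/Kv)$. The hyperplane class pulls back to $c_1(\cS^\vee)$. The set $B_\eta\setminus B_\eta^\circ$ maps into the closed subset $X_1$ of lines contained in $X_K$. By \eqref{EQfibre}, $e$ is therefore the degree of an $(\ii_1-1)$-dimensional cycle $\zeta$ in $\PP(V_K/Kv)$ which is supported on $X_1$.

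By Lemma \ref{LEManisotropic}, there are an extension $K'/K$ and an anisotropic subspace $V'\subset V_{K'}$ of codimension $\ii_1$. As $v\notin V'$, projection identifies $\PP(V')$ with a linear subspace of codimension $\ii_1-1$ in $\PP(V_{K'}/K'v)$. Under this identification, $\PP(V')\cap X_1$ lies in the quadric of $p|_{V'}$, which has no odd points over $K'$. The refined intersection product of $\zeta_{K'}$ with $\PP(V')$ is a zero-cycle class of degree $e$ on $\PP(V')\cap X_1$. Hence $e$ is even.
\end{proof}
\end{proposition}

\section{Main Results}\label{SECmain}

We now bring in $q$, and assume that $i\geq1$. Let $W$ be the underlying space of $q$. Choose a totally isotropic subspace of dimension $i$ in $W_{F(X)}$, and a complete flag in it. This gives a rational map from $X$ to a flag variety of $W$. Let $T$ be the closure of its graph. Then $T$ carries a totally isotropic subbundle $\cU\subset W\otimes\cO_T$ of rank $i$, filtered by subbundles whose successive quotients are line bundles $\cL_1,\dots,\cL_i$. We apply \S\ref{SECsecant} to this $T$.

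\subsection{The Hopf--Stiefel Inequality}
Put $x_r=\nu(\cL_r)$. Let $N_j\in A^{2j}(Z)$ be the sum of all monomials of degree $j$ in $x_1,\dots,x_i$, with $N_0=1$. Define
\begin{equation}\label{EQw}
w=\prod_{r=1}^i(1+t+x_r)^{-1}=\sum_{j\geq0}N_j(1+t)^{-i-j}\in A(Z).
\end{equation}
If $0<2j<d$, then $D-2j\geq\ii_1(p)-1$. So Proposition \ref{PROPspecial} gives
\begin{equation}\label{EQerror}
\int\omega\,t^{D-2j}N_j=0\qquad\text{for }0<2j<d.
\end{equation}

\begin{proposition}\label{PROPrelation}
We have $w_m=0$ for all $m>k$.
\begin{proof}
Consider the composite $\pi_*\cU\to W\otimes\pi_*\cO\to W\otimes\delta$. Let $z\in Z$ be an odd point, and write $\pi^{-1}(z)=\operatorname{Spec}E$. The fibre of $\pi_*\cU$ at $z$ is a totally isotropic subspace of $W_E$. The kernel of the composite at $z$ is the intersection of this subspace with $W_{F(z)}$, which is zero by Springer's theorem. Hence Lemma \ref{LEMinjective} applies to $\pi_*\cU\otimes\delta^{-1}\to W\otimes\cO$. The ranks differ by $\dim q-2i=k$. The source is filtered with quotients $\pi_*\cL_r\otimes\delta^{-1}$, so its total Chern class is $w^{-1}$ by Lemma \ref{LEMcover} (1).
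\end{proof}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{THMmain}]
Let $m\geq0$ satisfy $k<m<d$. Then $m\leq D$. By Proposition \ref{PROPrelation} and equations \eqref{EQw}, \eqref{EQerror} and \eqref{EQone}, we have in $\mathbb{F}_2$
$$ 0=\int\omega\,t^{D-m}w_m=\sum_{2j\leq m}\binom{-i-j}{m-2j}\int\omega\,t^{D-2j}N_j=\binom{-i}{m}. $$
Lemma \ref{LEMdigits} now gives $i\circ d\leq i+k=\dim q-i$.
\end{proof}

\subsection{The Case Where $d$ Is a Power of Two}
For the rest of this section we assume the hypotheses of Theorem \ref{THMborder}. Since $k<2^s$, the interval $[i,i+k]$ contains no multiple of $2^{s+1}$. If $d>2^s$, then Corollary \ref{CORconj} (2) would give $k\geq y_r2^r\geq2^s$. So $d=2^s$.

Let $p'$ be the restriction of $p$ to a nondegenerate subspace of dimension $2^s+1$. Its codimension is less than $\ii_1(p)$, so each of $p$ and $p'$ is isotropic over the function field of the other. Smooth isotropic quadrics are rational. Hence $p$ and $p'$ become isotropic over the same extensions of $F$, and they give the same value of $i$. Their upper motives are also isomorphic (\cite[\S4]{VishikMot}). Finally, $\Izh p'=2^s$ by Corollary \ref{CORclassical} (1). We may therefore replace $p$ by $p'$, so that
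$$ D=2^s-1,\qquad k\leq D. $$

Let $h$ be the hyperplane class of $X$. For $0\leq j\leq D$, define $\xi_j\in\CH^j(X)$ and an integer $e_j$ by
$$ \xi_j=f_*\big(c_j(-\cU)\cap[T]\big),\qquad 2e_j=\deg(\xi_j\,h^{D-j}). $$
Note that $e_0=1$. The next lemma shows that the parity of $e_j$ can be read off on $Z$.

\begin{lemma}\label{LEMhalf}
For line bundles $\cM_1,\dots,\cM_D$ on $T$, we have
$$ \int\nu(\cM_1)\cdots\nu(\cM_D)\equiv\tfrac12\deg\big(c_1(\cM_1)\cdots c_1(\cM_D)\cap[T]\big)\pmod2. $$
In particular, $e_j\equiv\int N_j\,x^{D-j}\pmod 2$.
\begin{proof}
Both sides are additive in each $\cM_r$, by Lemma \ref{LEMcover} (2). So we may assume that the $\cM_r$ are very ample. As $X$ is smooth, the open subscheme $\Hilb^2(X_0)\subset\Hilb^2(T)$ is smooth and geometrically irreducible of dimension $2D$. Let $H$ be its closure. A subscheme of length $2$ in $X_0$ spans a unique line, so $Z$ maps birationally onto $H$. The left side is thus the parity of the degree of the top Chern class of $\bigoplus_r\pi_*\cM_r$ on $H$.

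We compute this degree over an algebraic closure. By Bertini's theorem, general sections of the $\cM_r$ cut out a reduced finite scheme $\Sigma\subset X_0$. It has $2e$ points, where $2e$ is the degree on the right side. These sections induce a section of $\bigoplus_r\pi_*\cM_r$ with zero scheme $\Hilb^2(\Sigma)$. This consists of $\binom{2e}{2}$ reduced points in $\Hilb^2(X_0)$, and $\binom{2e}{2}\equiv e\pmod2$.

For the last assertion, note that $c_j(-\cU)$ is, up to sign, the sum of all monomials of degree $j$ in the $c_1(\cL_r)$.
\end{proof}
\end{lemma}

Put $\alpha=c-i$ and $\beta=i+k-c$. These are non-negative integers with sum $k$.

\begin{proposition}\label{PROPparity}
The integer $e_D$ is odd. If $\max\{\alpha,\beta\}\leq j<D$ and $2j>k$, then $e_j$ is even.
\begin{proof}
By Lemma \ref{LEMtautological}, we have $\omega=\sum_l\binom{D-l}{l}x^lt^{D-2l}$. Since $D=2^s-1$, the integers $l$ and $D-l$ are disjoint. So only the term $l=0$ survives, and $\omega=t^D$. Also $x\,\omega=c_2(\cS)c_D(V/\cS)=c_{D+2}(V\otimes\cO)=0$. With \eqref{EQone} and \eqref{EQerror}, this gives
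\begin{equation}\label{EQthree}
x\,t^D=0,\qquad\int t^{2D}=1,\qquad\int t^{2D-2l}N_l=0\quad\text{for }0<2l\leq D.
\end{equation}

Let $j$ satisfy $\max\{\alpha,\beta\}\leq j\leq D$ and $2j>k$. Note that $j=D$ is allowed. Put $\varepsilon=1$ if $j>\alpha$, and $\varepsilon=0$ if $j=\alpha$. In the second case $\beta<j$, because $2j>k$. Set
$$ P=(1+t)^{j-\varepsilon-\alpha}\,w. $$
The exponent is non-negative. By Proposition \ref{PROPrelation}, $P$ vanishes in degrees $>j-\varepsilon+\beta$. In particular, $P_{2j}=0$. By \eqref{EQw},
\begin{equation}\label{EQP}
(1+t)^cP=\sum_{l\geq0}N_l(1+t)^{j-\varepsilon-l}.
\end{equation}
On the right, the terms with $l<j$ live in degrees $<2j$, and those with $l>j$ in degrees $>2j$. So the component of degree $2j$ is $N_j$. On the left, $(1+t)^c\equiv1+t^{2^s}$ modulo $t^{2^{s+1}}$, because $c$ is an odd multiple of $2^s$. Since $2j<2^{s+1}$, we obtain
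$$ N_j=t^{D+1}P_{2j-D-1}. $$
If $j<D$, then $N_jx^{D-j}=0$ by \eqref{EQthree}, so $e_j$ is even by Lemma \ref{LEMhalf}. If $j=D$, we use \eqref{EQP} to expand $P_{D-1}$ in terms of the $N_l$. By \eqref{EQthree}, only $l=0$ contributes, and
$$ e_D\equiv\int t^{D+1}P_{D-1}\equiv\binom{D-\varepsilon-c}{D-1}\equiv\binom{D-\varepsilon}{D-1}\equiv1\pmod2. $$
Here the third congruence holds because $2^s\mid c$ and $D-1<2^s$.
\end{proof}
\end{proposition}

To finish, we use one case of Vishik's theorem on excellent connections. We say that the Tate motive $\mathbb{F}_2(a)$ has weight $a$.

\begin{theorem}[{\cite[Thm.~1.3]{VishikExc}}]\label{THMvishik}
Let $X$ be an anisotropic quadric of dimension $2^s-1$ over a field of characteristic not $2$, and let $1\leq a<2^{s-1}$. If a direct summand of the motive of $X$ contains the Tate motive of weight $a$ over an algebraic closure, then it also contains that of weight $a+2^{s-1}-1$.
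\end{theorem}

\begin{proof}[Proof of Theorem \ref{THMborder}]
Let $Y$ be the quadric of $q$, of dimension $2i+k-2$, with hyperplane class $h_Y$. Let $\theta\in\CH_{D+i-1}(X\times Y)$ be the push-forward of $[\PP(\cU)]$. Viewing $\theta$ as a correspondence, we have $\theta^*(h_Y^{i-1+j})=\xi_j$. Put $m=i+k-1-D$. Then $0\leq m\leq i-1$, because $i+k\geq c\geq2^s$ and $k\leq D$.

Over an algebraic closure $\overline F$, the Chow group of $X$ has a basis consisting of the classes $h^a$ and the classes $l_a$ of $a$-dimensional linear subspaces, for $0\leq a<2^{s-1}$. Moreover $h^{D-a}=2l_a$ (see \cite[\S68]{EKM}). For such $a$, the class $\theta_*(h^a)$ has dimension $D-a+i-1>\frac12\dim Y$. Over $\overline F$ it is therefore a multiple of a power of $h_Y$. Comparing degrees gives
\begin{equation}\label{EQtheta}
\theta_*(h^a)=e_{D-a}\,h_Y^{m+a}.
\end{equation}

(1) If $p_L$ is isotropic, then $L(p)/L$ is purely transcendental, so $\ii_0(q_L)\geq i$. Conversely, suppose that $\ii_0(q_L)\geq i$. Then $Y_L$ contains a linear subspace of dimension $m$. By \eqref{EQtheta} with $a=0$, its image under $\theta^*$ is a zero-cycle class of degree $e_D$ on $X_L$. This degree is odd, so $p_L$ is isotropic.

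(2) A conic is of Rost type, so $s\geq2$. Assume for a contradiction that $\max\{\alpha,\beta\}<3\cdot2^{s-2}$. Consider the composite of correspondences
$$ \gamma=\theta^{t}\circ\big((1\times h_Y^{D-k})\cdot\theta\big)\in\CH_D(X\times X). $$
For classes $\mu,\mu'$ on $X_{\overline F}$, we have $\deg(\gamma\cdot(\mu\times\mu'))=\deg(h_Y^{D-k}\cdot\theta_*\mu\cdot\theta_*\mu')$. Take $\{\mu,\mu'\}=\{h^a,l_a\}$. By \eqref{EQtheta} and the equality $D-k+m=i-1$, this degree is $e_{D-a}\deg(\xi_a\,l_a)=e_{D-a}e_a$. Therefore
$$ \gamma_{\overline F}=\sum_{0\leq a<2^{s-1}}e_ae_{D-a}\,(h^a\times l_a+l_a\times h^a). $$
Modulo $2$ this is an idempotent. By Rost's nilpotence theorem (\cite[\S67]{EKM}), it comes from a direct summand of the motive of $X$. The set $\Lambda$ of weights of this summand consists of the integers $a$ and $D-a$ for which $e_ae_{D-a}$ is odd.

By Proposition \ref{PROPparity}, $\Lambda$ contains $0$ and $D$. It contains no $a$ with $1\leq a\leq2^{s-2}$, since $j=D-a$ then satisfies $j\geq3\cdot2^{s-2}-1\geq\max\{\alpha,\beta\}$ and $2j>k$. Suppose that $a\in\Lambda$ with $2^{s-2}<a<2^{s-1}$. Theorem \ref{THMvishik} gives $a+2^{s-1}-1\in\Lambda$. By symmetry $2^{s-1}-a\in\Lambda$, which we have just excluded. Hence $\Lambda=\{0,D\}$. The motive of an anisotropic quadric has no summand of rank one, so this summand is the upper motive. Thus $p$ is of Rost type, a contradiction.
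\end{proof}

\section{Optimality of Theorem \ref{THMmain} and Examples}\label{SECoptimal}

\subsection{Optimality}
We combine the construction used for quasilinear forms in \cite[\S5]{ScullyKM} with Pfister's argument on products of sums of squares (\cite{Pfister}).

\begin{proposition}\label{PROPoptimal}
Let $F_0$ be a field, and let $d$, $i$ and $n$ be positive integers with $n\geq i\circ d$. Then there are anisotropic forms $p$ and $q$ over a purely transcendental extension $F$ of $F_0$ with $\Izh p=d$, $\ii_0(q_{F(p)})=i$ and $\dim q=n+i$.
\begin{proof}
Choose $M\geq1$ with $2^M\geq n$, and let $E=F_0(z_1,\dots,z_M)$. Define anisotropic Pfister forms over $E$ by $\psi_1=x_1^2+x_1x_2+z_1x_2^2$ and $\psi_{m+1}=\psi_m\perp z_{m+1}\psi_m$. Let $\phi_a$ be the restriction of $\psi_M$ to the first $a$ coordinates. We claim that, over any extension of $E$, a value of $\phi_a$ times a value of $\phi_b$ is a value of $\phi_{a\circ b}$.

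We induct on $a+b$, and may assume that $2\leq a\leq b$. Let $2^m<b\leq2^{m+1}$. If $a>2^m$, then $a\circ b=2^{m+1}$, and the claim holds because the values of $\psi_{m+1}$ are closed under multiplication. Suppose that $a\leq2^m$, and put $b'=b-2^m$. Then $\phi_b=\psi_m\perp z_{m+1}\phi_{b'}$ and $a\circ b'\leq2^m$. By induction, the product is a value of $\psi_m\perp z_{m+1}\phi_{a\circ b'}=\phi_{2^m+a\circ b'}$. Finally, $2^m+a\circ b'\leq a\circ b$. Indeed, for $r\leq m$ the $r$th terms defining $a\circ b$ and $a\circ b'$ differ by $2^m$, and for $r>m$ the $r$th term of $a\circ b$ is at least $2^{m+1}$. This proves the claim.

Now let $F=E(z)$, and set $p=\phi_d\perp\langle-z\rangle$ and $q=\phi_n\perp-z\phi_i$. Both forms are anisotropic. The field $F(p)$ is the rational function field $E(x_1,\dots,x_d)$, with $z=\phi_d(x_1,\dots,x_d)$. So $\phi_d$ and $\phi_n$ stay anisotropic over $F(p)$. This gives $\ii_1(p)=1$ and $\ii_0(q_{F(p)})\leq i$. By the claim, every value of $z\phi_i$ over an extension of $F(p)$ is a value of $\phi_n$. The representation theorem (\cite[Thm.~17.12]{EKM}) then gives an isometric embedding of $z\phi_i$ in $\phi_n$ over $F(p)$. Its graph is a totally isotropic subspace of dimension $i$ for $q$.
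\end{proof}
\end{proposition}

\begin{remark}\label{REMnormdegree}
For quasilinear forms and small $k$, the modulus $2^{s+2}$ in Corollary \ref{CORconj} (2)(a) can be replaced by the norm degree of $p$, which may be as large as $2^{\dim p-1}$ (\cite[\S4]{ScullyKM}). The situation in characteristic not $2$ is different. By Hoffmann's Main Lemma in \cite{Hoffmann}, over a suitable unirational extension every $p$ becomes a subform of an anisotropic $(s+2)$-fold Pfister form $q$. For this pair, $k=0$ and $\dim q=2^{s+2}$. So no invariant of $p$ that is unchanged by unirational extensions can raise the modulus.
\end{remark}

\subsection{Examples}
By Theorem \ref{THMmain} and Proposition \ref{PROPoptimal}, the least value of $k$ for given $d$ and $i\geq1$ is $i\circ d-i$, and all larger values occur.

\begin{example}
For $4\leq d\leq7$, the least value of $k$ depends only on $i$ modulo $8$:
\begin{center}
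\begin{tabular}{c|cccccccc}
$i\bmod8$&1&2&3&4&5&6&7&0\\\hline
$d=4$&3&2&1&0&3&2&1&0\\
$d=5$&4&4&4&4&3&2&1&0\\
$d=6$&5&4&5&4&3&2&1&0\\
$d=7$&6&6&5&4&3&2&1&0
\end{tabular}
\end{center}
\end{example}

\begin{example}
Let $\dim p=17$, so that $d=16$, and let $\dim q$ be an odd multiple of $16$. Corollary \ref{CORconj} (1) gives $k\geq16$. The value $k=14$ lies outside the range $\dim p>2k-2^{s-1}$ of \cite{ScullySep}, and is now excluded for all such $q$.
\end{example}

\end{document}
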